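# Generic regularity of Kähler–Einstein metrics in families of Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pan and Trusiani proved that Kähler–Einstein metrics vary continuously in one-parameter families of singular Fano varieties with discrete automorphism group. We prove that, for every $m$, the variation is of class $C^m$ over a dense Zariski open subset of the base. The klt singularities, the automorphism groups and the dimension of the base are arbitrary. The same regularity holds for the Kähler–Einstein currents and the Weil–Petersson form. The proof compares neighbouring fibres through automorphisms of a non-Archimedean field. It rests on a Runge theorem of bounded degree for arbitrarily small Kähler–Einstein balls.

## Introduction

A Kähler–Einstein metric on a klt $\mathbb Q$-Fano variety $X$ is given by a bounded solution of a complex Monge–Ampère equation. It is smooth on $X^{\rm reg}$ and unique up to $\mathrm{Aut}^\circ(X)$ [BBEGZ]. This article concerns its dependence on $X$.

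For manifolds with discrete automorphism group the dependence is smooth, by the implicit function theorem [Koi]. That argument needs a model of the metric near the singular set, which is not available for general klt singularities. Uniform bounds and continuity were obtained by Spotti–Sun–Yao [SSY] for smoothings, and by Pan–Trusiani [PT, Thm. B] for arbitrary one-parameter families with discrete automorphism group. Li–Wang–Xu [LWX] proved continuity of Weil–Petersson potentials in the smoothable case. In non-positive curvature, uniform bounds are proved in [DGG], and derivatives in the base direction are studied under additional hypotheses in [Gue, CGP]. We know of no result giving even one such derivative for general klt Fano fibres.

### Regularity in the parameter

**Setting (F).** Let $S$ be an irreducible complex algebraic variety. Let $\pi:\mathcal X\to S$ be a flat projective family of $\mathbb Q$-Fano varieties $X_t$ of dimension $n\ge2$, with $-K_{\mathcal X/S}$ $\mathbb Q$-Cartier. Assume that every fibre admits a Kähler–Einstein metric.

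Locally over $S$, embed $\mathcal X$ by a basis $Z_0,\dots,Z_N$ of sections of $L=-k_0K_{\mathcal X/S}$. Put $\theta=k_0^{-1}i\partial\bar\partial\log\sum|Z_\alpha|^2$, and let $\mu_t=(\sum|Z_\alpha|^2)^{-1/k_0}$ be the adapted measure. A *Kähler–Einstein potential* is a bounded $\theta$-psh solution of
$$\omega_t^n=e^{-\varphi_t}\mu_t,\qquad \omega_t=\theta|_{X_t}+i\partial\bar\partial\varphi_t .$$

**Theorem A.** *In Setting (F), for every $m$ there is a dense Zariski open set $S_m\subset S^{\rm reg}$ with the following property. Near each point of $S_m$ one can choose Kähler–Einstein potentials such that:*

1. *$(x,t)\mapsto\varphi_t(x)$ is of class $C^m$ on the smooth locus of $\pi$;*
2. *$t\mapsto\int_{X_t}\chi\wedge\omega_t^k$ is of class $C^m$ for every $0\le k\le n$ and every smooth $(n-k,n-k)$-form $\chi$ on $\mathcal X$;*
3. *the Monge–Ampère energy $\mathbf E_t(\varphi_t)$ and the Weil–Petersson form are of class $C^m$.*

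By Noetherian induction, $S$ has for each $m$ a finite algebraic stratification along which these conclusions hold. In the setting of [PT] we obtain the following.

**Theorem B.** *Let $\mathcal X\to\mathbb D$ be a $\mathbb Q$-Gorenstein holomorphic family of $\mathbb Q$-Fano varieties. Assume that $X_0$ is Kähler–Einstein and that $\mathrm{Aut}(X_0)$ is discrete. For every $m$ there is $r_m>0$ such that, over $0<|t|<r_m$, the Kähler–Einstein metrics are of class $C^m$ on the smooth locus of the family, and the currents $\omega_t^k\wedge[X_t]$ are of class $C^m$ in $t$.*

An exceptional set is to be expected. The local model for smoothing a surface node has potential $(|z|^2+|t|)^{1/2}$ on $\{z_1^2+z_2^2+z_3^2=t\}$, which is not differentiable at $t=0$. Theorem A gives Taylor expansions of all orders at a very general point. We do not prove that $S_m$ can be chosen independently of $m$.

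### Highlights of the proofs

The analytic ingredient says that small balls have bounded algebraic complexity. Write $d_x$ for the Kähler–Einstein distance to $x$.

**Proposition C.** *There are $A,r_0>0$, depending only on the dimension, the volume and $k_0$, with the following property. Let $r\le r_0$. On $B(x,r)$, let $e$ be a holomorphic section of $L$ with $\frac12\le|e|\le2$, and let $f$ be holomorphic with $|f|\le1$. For every integer $M\ge1$ there are $k\le AM$ and $s\in H^0(X,kL)$ with*
$$|s/e^k-f|\le (Ad_x/r)^M\ \text{ on }B(x,r),\qquad |s|\le(2+d_x/r)^{AM}\ \text{ on }X .$$

The algebraic ingredient replaces a trivialization of the family. A generic sequence of parameters $t_i$ and a sequence of small steps $h_i$ define elements of a non-Archimedean field. Some automorphism of this field sends $t$ to $t+h$ and moves *every* element by a relative amount $O(h)$. It maps $X_t$ to $X_{t+h}$, and Proposition C lets it transport holomorphic functions at all scales. It plays the role of Mostowski's Lipschitz trivializations [Mos].

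We show that this map is almost an isometry, by an improvement-of-flatness argument modelled on Chiu–Székelyhidi [CS]. Finite differences of all orders are then estimated by linear theory.

### Organization of the article

Section 1 collects the metric background and Section 2 proves Proposition C. Section 3 constructs the comparison maps. Sections 4 and 5 estimate first and higher differences. Section 6 proves Theorems A and B.

## 1. Preliminaries

Choose $k_0$ so divisible that $L=-k_0K_X$ embeds every K-semistable $X$ of the given dimension and volume as a projectively normal variety [Xu]. In §§1.1–1.2 and Section 2, $(X,\omega)$ is Kähler–Einstein, and constants depend only on $n$, the volume and $k_0$. Distances and norms are those of $\omega$, and $\Delta=\mathrm{tr}_\omega i\partial\bar\partial$.

### 1.1. Metric structure

**Theorem 1.1** (Guo–Song–Sturm [GSS, Cor. 1.2, Thm. 1.4]). *The completion of $(X^{\rm reg},\omega)$ is a non-collapsed $\mathrm{RCD}(1,2n)$ space homeomorphic to $X$. If $k_0$ is sufficiently divisible, then for all $k\ge1$ and $x\in X$ there is a peak section $s\in H^0(X,kL)$, with $|s(x)|=1$ and $\int|s|^2(k\omega)^n\le C$.*

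We use the following standard consequences.

- Balls of radius $r\le 1$ have volume comparable to $r^{2n}$, and $X^{\rm sing}$ has zero capacity.
- The mean value inequality, Laplacian comparison, the gradient estimate for Poisson's equation [Jia] and the segment inequality [Den] hold.
- After adding a constant, the Green kernel is comparable to $d^{2-2n}$ [JLZ]. The Green operator satisfies $\Delta Gg=\bar g-g$, where $\bar g$ is the mean of $g$.
- Hörmander's estimate holds on the regular parts of $X$ and of analytic polyhedra, since these carry complete Kähler metrics.
- Sections of $kL$ satisfy $\sup|s|+k^{-1/2}\sup|\nabla s|\le C\|s\|_{L^2(k\omega)}$ [Sz, GSS].

**Lemma 1.2.** *There is $r_0>0$ such that the following hold for $r\le r_0$.*

1. *If $d(x,y)\ge Ck^{-1/2}$, some $s\in H^0(X,kL)$ has $s(x)=0$, $|s(y)|=1$ and $|s|\le C$.*
2. *Let $s_0\in H^0(X,L)$ be a peak section at $x$. On $B(x,2r)$ there is a holomorphic $f$ such that $\psi=-k_0^{-1}\log|s_0|^2+\mathrm{Re}f$ satisfies $|\psi|\le Cr^2$.*
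3. *If $r/\Lambda\le d(x,y)\le r$, some holomorphic $f$ on $B(x,2r)$ has $|f|\le1$, $f(x)=0$ and $|f(y)|\ge c(\Lambda)>0$.*

*Proof.* (1) Cut off peak sections at $x$ and $y$ at radius $Rk^{-1/2}$. Hörmander's estimate corrects them with error $O(1/R)$. For large $R$, take a linear combination.

(2) Let $s_j\in H^0(X,2^jL)$ be peak sections at $x$. On $B(x,c2^{-j/2})$ the gradient bound gives $\frac12\le|s_j|\le2$, and keeps $s_{j+1}/s_j^2$ within $\frac12$ of its value at $x$. This quotient therefore has a logarithm. Take $\psi=-(2^jk_0)^{-1}\log|s_j|^2$ with $2^{-j/2}$ comparable to $r$.

(3) Apply (1), and trivialize $kL$ using (2). ∎

### 1.2. Limits

Define the regularity scale
$$\rho(x)=\sup\{r\le1: B(x,r)\subset X^{\rm reg},\ |\mathrm{Rm}|\le r^{-2}\text{ on }B(x,r)\}.$$
It is $1$-Lipschitz and vanishes on $X^{\rm sing}$. A *blow-up* is a pointed Gromov–Hausdorff limit $Z$ of spaces $(X_i,r_i^{-1}d,x_i)$ with $r_i\to0$. The next proposition belongs to the theory of [DS1, Sz, GSS]; we derive the form we need.

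**Proposition 1.3.** *Convergence to a blow-up $Z$ is smooth outside a closed set of zero capacity. Every continuous function on $Z$ that is holomorphic off this set is, on each ball, a uniform limit of holomorphic functions on balls of $X_i$. Moreover,*
$$\mathrm{vol}\big(B(x,r)\cap\{\rho\le\delta r\}\big)\le C\delta^{5/2}r^{2n}.\tag{1.1}$$

*Proof.* Work on a fixed large rescaled ball. Lemma 1.2(3) gives a bounded holomorphic map that vanishes at $x_i$ and is bounded away from zero on a sphere. By Lelong's volume inequality, there are $n$ components $f_1,\dots,f_n$ for which $J_i=|df_1\wedge\dots\wedge df_n|$ has supremum bounded below inside that sphere.

The $J_i$ are equicontinuous and $\log J_i$ is subharmonic. So the zero set of a limit $J$ has zero capacity. Where $J_i\ge c$, the vector fields dual to the $df_\alpha$ extend by normality, and Zariski's lemma shows that $X_i$ is smooth. There $(f_\alpha)$ is locally a uniformly bi-Lipschitz chart, and the Evans–Krylov theorem gives smooth convergence.

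To approximate a holomorphic function, cut it off near $\{J=0\}$ and transplant it to $X_i$. Then solve $\bar\partial$ on an analytic polyhedron from Lemma 1.2(3), with the weight of Lemma 1.2(2).

Suppose now that $Z$ is a cone splitting off $\mathbb R^{2n-2}$. It is not a half-space, whose boundary has positive capacity. The limit complex structure is parallel, so $Z$ is the product of $\mathbb C^{n-1}$ and a flat cone biholomorphic to $\mathbb C$. Approximate its $n$ coordinates. The resulting maps are finite of degree one over a ball, hence biholomorphic onto it. Their Jacobians have no zeros, and Harnack's inequality bounds them below. Thus $\rho(x_i)\ge cr_i$.

By compactness, a ball of radius $r$ close enough to the ball about the vertex of such a cone has $\rho\ge cr$ at its centre. The estimate of [ABS] for the quantitative stratum of dimension $2n-3$ gives (1.1). ∎

**Theorem 1.4** (Donaldson–Sun [DS1, §4], [DS2, §2 and Appendix]).

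1. *A blow-up which is a metric cone is a normal affine variety with a Ricci-flat Kähler cone metric. Its Reeb field generates holomorphic isometries, and the degrees of its homogeneous holomorphic functions are algebraic numbers.*
2. *Any sequence $X_i$, embedded by orthonormal bases of $H^0(X_i,L)$, subconverges to a Kähler–Einstein $\mathbb Q$-Fano variety. The convergence holds in the Hilbert scheme and in the Gromov–Hausdorff sense, and the potentials converge uniformly.*

In those papers the $X_i$ are manifolds. They enter the proofs through the conclusions of Theorem 1.1, Lemma 1.2 and Proposition 1.3, and through the gradient estimates, so the proofs apply here. See [HaS] for an intrinsic treatment of such cones.

Call $r$ *$\tau$-conical* at $x$ if $r\le\tau$ and $(X,r^{-1}d,x)$ is $\tau$-close to a metric cone pointed at its vertex. By Bishop–Gromov monotonicity and its rigidity case [DPG], all but $C(\tau)$ dyadic scales are $\tau$-conical.

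By (1.1), each ball of radius $C\delta$ contains a point with $\rho\ge\delta$. Set $H_\delta=\delta^{-2}G\mathbf 1_{\{\rho\le\delta\}}$. Summing (1.1) over dyadic annuli gives
$$0\le H_\delta\le C\min\{1,(\delta/\rho)^{1/2}\},\qquad H_\delta\ge c\ \text{ on }\{\rho\le\delta/2\},\qquad \Delta H_\delta\le-\delta^{-2}\mathbf 1_{\{\rho\le\delta\}}+C\delta^{1/2}.\tag{1.2}$$
These estimates persist for the metrics $r^{-2}\omega$, $r\le1$.

### 1.3. A choice of potentials

**Proposition 1.5.** *In Setting (F), suppose that $S$ is smooth and $\dim\mathrm{Aut}(X_t)$ is constant. Near any $t^*\in S$ there are Kähler–Einstein potentials $\varphi_t$ and finitely many holomorphic sections $x_\nu(t)\in X_t^{\rm reg}$ such that:*

1. *$\varphi$ is bounded, and continuous at each point of $X_{t^*}$;*
2. *$\varphi_t(x_\nu(t))$ is independent of $t$;*
3. *uniformly in $t$, the nonzero eigenvalues of $\Delta+1$ are bounded away from zero, and $\sup|u|\le C\sum_\nu|u(x_\nu(t))|$ for $u\in\mathcal N_t:=\ker(\Delta+1)$.*

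*Proof.* Take a sequence $t\to t^*$. By Theorem 1.4(2) and separatedness of K-moduli [Xu], there are $g_t\in PGL_{N+1}$ with $g_tX_t\to X_{t^*}$ along a subsequence, and with convergent potentials.

The orbit of $X_{t^*}$ is closed in the K-semistable locus, which has a good quotient [Xu]. So Luna's slice theorem applies. Moving $X_t$ and $g_tX_t$ into the slice by elements tending to the identity, we get two points in the same $\mathrm{Aut}(X_{t^*})$-orbit. Their stabilizers have full dimension, so they contain $\mathrm{Aut}^\circ(X_{t^*})$. Hence $g_t$ is bounded modulo $\mathrm{Aut}(X_t)$.

The Lie algebras of the $\mathrm{Aut}(X_t)$ form a vector bundle. By uniqueness modulo $\mathrm{Aut}^\circ$, we can therefore make the potentials converge to a prescribed $\varphi_{t^*}$. This gives (1).

The gradient estimate for the $Z_\alpha$ now gives $\theta\le C\omega_t$. By Evans–Krylov, all fibrewise derivatives of $\varphi$ are locally uniformly bounded on the smooth locus of $\pi$.

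For $u\in\mathcal N_t$, Bochner's formula gives $\bar\partial^*\bar\partial\nabla^{1,0}u=0$. Since $\nabla u$ is bounded and the singular set has zero capacity, $\nabla^{1,0}u$ is holomorphic. Conversely, holomorphic vector fields are spanned by Killing fields [BBEGZ], whose Hamiltonians are bounded eigenfunctions. So $\dim\mathcal N_t$ is constant. Choose the $x_\nu$ so that evaluation is an isomorphism on $\mathcal N_{t^*}$. Spectral convergence [GMS] gives (3).

Extend the fields $\nabla u$, $u\in\mathcal N_{t^*}$, continuously to infinitesimal automorphisms of nearby fibres. Pull $\omega_t$ back by their time-one flows and evaluate the potential at the $x_\nu(t)$. These maps of $u$ converge in $C^1$ as $t\to t^*$. The limit is a local diffeomorphism at $0$, because the flow changes the potential with initial velocity a fixed nonzero multiple of $u$. The inverse function theorem gives a correction, tending to the identity, that achieves (2). ∎

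## 2. Holomorphic functions on small balls

### 2.1. Approximation by pluriharmonic functions

**Lemma 2.1.** *Suppose $|u|\le r^2$ and $|\Delta u|\le1$ on $B(x,r)$. For $\eta>0$ and $r'\le r$ there is a holomorphic $f$ on $B(x,r')$ with $|u-\mathrm{Re}f|\le C_\eta(r/r')^\eta r'^2$.*

*Proof.* We first recall a Liouville theorem (cf. [HeS, CS]). On a conical blow-up, let $v$ be harmonic and homogeneous of degree $\lambda<2$, with weight $q$ under the Reeb flow. After conjugation, $q\ge0$. For the Gaussian weight, $v$ is an eigenfunction of $\bar\partial^*\bar\partial$ with eigenvalue $(\lambda-q)/2<1$. By Hörmander's estimate the nonzero spectrum lies in $[1,\infty)$, so $v$ is holomorphic.

Now expand in homogeneous harmonics. A harmonic function bounded by $1$ on the unit ball of the cone is, on the ball of radius $\lambda\le\frac14$, within $C_0\lambda^2$ of the real part of an entire function. Here $C_0$ is uniform.

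Put $E(R)=R^{-2}\inf_f\sup_{B(x,R)}|u-\mathrm{Re}f|$. By compactness and Proposition 1.3, for each $\lambda$ there is $\tau$ such that
$$E(\lambda R)\le2C_0E(R)+C(\lambda)$$
at $\tau$-conical scales $R$. At the boundedly many other dyadic scales, use $E(\lambda R)\le\lambda^{-2}E(R)$. Choose a dyadic $\lambda$ with $\lambda^{-\eta}>2C_0$ and iterate. ∎

### 2.2. Weights with bounded slope

A *$\Lambda$-weight at scale $r$*, where $\Lambda\geq1$, is a $\Lambda\omega$-psh function $\Psi$ on $X$ such that
$$\Psi\ge0\ \text{ on }\{r/4\le d_x\le r/2\},\qquad \Psi\le\Lambda+\max\{\log(d_x/r),\ \Lambda\log(d_x/r)\}.$$
With $\lambda=e^{-\Lambda-1}$, it satisfies $\Psi\le-1$ on $B(x,\lambda r)$. Suppose $u$ is psh on $B(x,r)$ and $|u|\le C_1$ on $\{\lambda r/2\le d_x\le r/2\}$. Then the following formulas agree on overlaps and define a $2C_1\Lambda\omega$-psh function:
$$\Psi*u=\begin{cases}u&d_x<\lambda r,\\ \max\{u,\ 2C_1\Psi+C_1\}&\lambda r/2<d_x<r/2,\\ 2C_1\Psi+C_1&d_x>r/4.\end{cases}$$

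**Lemma 2.2.** *For a uniform $\Lambda$, there are $\Lambda$-weights at all points and all dyadic scales $r\le r_0$.*

*Proof.* At a fixed initial scale, fix a large $k$ and add a constant to
$$\log\sup\{|s|:s\in H^0(X,kL),\ \sup|s|\le1,\ s(x)=0\}.$$
This is a weight by Lemma 1.2(1). To pass from $r$ to $r/2$, glue in $u=\log\sup|f|$, where $f$ runs over holomorphic functions on $B(x,2r)$ with $|f|\le1$ and $f(x)=0$. By Lemma 1.2(3), the new constant depends only on the old one.

Only boundedly many scales are not conical. It therefore suffices to cross an arbitrarily long conical range in one step.

**Step 1: a persistent space of functions.** We use the three-circle method of [DS2]. By Lemma 1.2(3) and homogeneous expansion, there is a uniform $\nu$ such that, on every conical blow-up, the space $R_\nu$ spanned by homogeneous holomorphic functions of degree in $(0,\nu)$ vanishes simultaneously only at the vertex. Take $\nu$ transcendental, so that it is never a degree.

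Let $\|\cdot\|_R$ be the averaged $L^2$ norm on $B(x,R)$. Let $\mathcal K(R)$ be the set of holomorphic $f$ on $B(x,R)$ with $f(x)=0$ and $\|f\|_R\le2^\nu\|f\|_{R/2}$. Let $N(R)$ be the largest dimension of a linear subspace of $\mathcal K(R)$. For suitable $\tau,J,c$, we claim at all $\tau$-conical scales:

- (a) $\mathcal K(R)\subset\mathcal K(R/2)$;
- (b) $N(R)=N(R/2)\le C$;
- (c) if $V$ has dimension $N(R)$ and lies in $\mathcal K(2^jR)$ for $0\le j\le J$, then at each $y$ with $R/8\le d_x(y)\le R$ some $f\in V$ has $\|f\|_R=1$ and $|f(y)|\ge c$.

Argue along a sequence with $\tau\to0$ and $J\to\infty$. A failure of (a) gives, by logarithmic convexity of the norms on the limit cone, a nonzero homogeneous function of degree $\nu$. This is impossible.

For (b), Proposition 1.3 gives $N(R)\ge\dim R_\nu$. A subspace of $\mathcal K(R)$ has a limit of the same dimension containing no nonzero function of order greater than $\nu$, which gives the reverse inequality. The same applies at $R/2$.

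In (c), $V$ converges to a space of entire functions of growth at most $\nu$. By its dimension, this space is $R_\nu$.

**Step 2: crossing the range.** Suppose all dyadic scales in $[r',2^Jr]$ are $\tau$-conical, and that $\Psi$ is a $\Lambda$-weight at scale $r$. We may assume $r'/r$ is small in terms of $\Lambda$.

Choose $V\subset\mathcal K(2^Jr)$ of maximal dimension. By (a) and (b), property (c) applies throughout $[r',r]$. Take a basis $(f_\alpha)$ of $V$ that is orthonormal for $\|\cdot\|_r$ and orthogonal for $\|\cdot\|_{r'}$. Write $\|f_\alpha\|_{r'}=(r'/r)^{\nu_\alpha}$. The gradient estimate and the definition of $\mathcal K$ give $\frac12\le\nu_\alpha\le\nu$. Set
$$u=\max_\alpha\nu_\alpha^{-1}\log|f_\alpha| .$$
By (c), $|u|\le C(\Lambda)$ on $\{\lambda r/2\le d_x\le r/2\}$.

The function $u'=u-\log(r'/r)$ is given by the same formula with the basis normalized at scale $r'$. Hence:

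- $u'\ge-C$ on $\{r'/4\le d_x\le r'/2\}$;
- $u'\le C+\nu^{-1}\log(d_x/r')$ for $d_x\le r'$;
- $u'\le C+2\nu\log(d_x/r')$ for $r'\le d_x\le r$.

So $\nu\,(\Psi*u-\log(r'/r)+C)$ is a weight at scale $r'$, with constant depending only on $\Lambda$. ∎

### 2.3. Proof of Proposition C

We may take $r$ dyadic. Let $\Psi$ be a weight at scale $r$. At a fixed larger multiple of $r$, glue $\psi/r^2$ from Lemma 1.2(2) into a weight. This gives a $C\omega$-psh function $\Psi_1\le C\log(2+d_x/r)$ which on $B(x,r)$ is uniformly bounded and satisfies $i\partial\bar\partial\Psi_1=r^{-2}\omega$.

Put $\Phi=2(M+n)\Psi+\Psi_1$ and $k=C_2M$ with $C_2$ large. Let $\chi$ be a cutoff equal to $1$ on $B(x,r/4)$ and supported in $B(x,r/2)$. Hörmander's estimate solves $\bar\partial g=\bar\partial(\chi fe^k)$ with
$$\int_X|g|^2e^{-\Phi}\omega^n\le C^Mr^{2n}.$$
Set $s=\chi fe^k-g$. For $d_x(y)\le r/8$, the mean value inequality on $B(y,d_x(y))$ gives $|g(y)|\le(Cd_x(y)/r)^M$. On balls of radius $r$ it gives $|s|\le(2+d_x/r)^{CM}$. Both assertions follow for large $A$. ∎

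Apply Proposition C to the functions of Lemma 1.2(3), with $r=2A\,d(y,y')$ and a fixed large $M$. For distant points use Lemma 1.2(1). After enlarging $A$, we obtain for all $y\ne y'$ a section of $kL$, $k\le A$, with
$$s(y)=0,\qquad|s(y')|=1,\qquad|s|\le\big(2+d_y/d(y,y')\big)^A.\tag{2.1}$$

## 3. Comparing fibres by field automorphisms

### 3.1. Asymptotic numbers

Fix a nonprincipal ultrafilter on $\mathbb N$ and a positive sequence $\varepsilon=(\varepsilon_i)$ tending to $0$. From now on numbers, points, functions and varieties are sequences indexed by $i$. The index is suppressed, and relations are required for almost all $i$. Exponents, degrees and orders of differentiation are independent of $i$.

Write $b\lesssim b'$, or $b=O(b')$, if $|b|\le\varepsilon^{-\eta}b'$ for every $\eta>0$. Write $b\approx b'$ if this holds in both directions. A number is *moderate* if it is $O(\varepsilon^{-M})$ for some $M$, and *negligible* if it is $O(\varepsilon^M)$ for all $M$.

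Moderate complex numbers modulo negligible ones form Robinson's field $K$. The exponent $\lim\log|b|/\log\varepsilon$ is a valuation on $K$, with absolute value $\|\cdot\|$. The field is algebraically closed and spherically complete, with residue characteristic zero [Lux].

A function given by a sequence of functions is *internal*. Other rules assigning numbers to points are *external*. An internal estimate that holds at every point of an internal set is uniform there: choose a worst point for each $i$. We apply analysis only to internal functions.

**Lemma 3.1.** *A derivation of a trivially valued subfield of $K$ extends to a derivation $\partial$ of $K$ with $\|\partial b\|\le\|b\|$ for all $b$.*

*Proof.* Compare the monotone derivations of [ADH]. Let $\partial:K'\to K$ be a maximal extension satisfying the inequality.

Strict henselization is a limit of étale extensions of the valuation ring and preserves the value group. The inequality extends to it, so $K'$ is strictly henselian. Suppose $b^p\in K'$, with $p$ prime and $\|b\|\notin\|K'\|$. Then $\|\sum_{j<p}c_jb^j\|=\max\|c_jb^j\|$, so the inequality extends to $K'(b)$. Thus the value group of $K'$ is divisible. In residue characteristic zero, it follows that $K'$ is algebraically closed.

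If $b\notin K'$, the closed balls with centre $\partial c$ and radius $\|b-c\|$, for $c\in K'$, meet pairwise. Define $\partial b$ to be a point of their intersection. The inequality holds for each $b-c$, hence for their products and quotients, hence on $K'(b)$. So $K'=K$. ∎

### 3.2. The comparison maps

Shrink $S$ so that it is smooth and affine with étale coordinates, $\mathcal X\subset\mathbb P^N\times S$, and $\dim\mathrm{Aut}(X_t)$ is constant. These data are defined over a countable algebraically closed field $\Bbbk\subset\mathbb C$.

Let $(t_i^*)$ be a *generic sequence*: each nonzero $g\in\Bbbk[S]$ vanishes at only finitely many $t_i^*$. Near $t_i^*$, choose potentials by Proposition 1.5. Consider the following countably many quantities:

- $|g|^{\pm1}$ and the derivatives of $g$, for nonzero $g\in\Bbbk[S]$;
- the constants in Proposition 1.5 and the derivatives of the sections $x_\nu$, together with $\rho(x_\nu)^{-1}$;
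- for each $k$, the norm of an operator extending sections of $kL$ on $X_t$ to polynomials.

Each is locally bounded near $t_i^*$ for large $i$. So all are $O(1)$ on neighbourhoods $U_i$ of $t_i^*$, provided $U_i$ and $\varepsilon_i$ are small enough. We always assume this.

Fix one coordinate on $S$, a point $t\in U$, and a step $h$ with $0<|h|\le\varepsilon$. Write $X_j,\omega_j,\varphi_j,d_j$ for the data over $t+jh\in U$, $0\le j\le m$. Evaluation at $t$ embeds $\Bbbk(S)$ in $K$ as a trivially valued field. Extend the coordinate derivation by Lemma 3.1 and put
$$\sigma_j(b)=\sum_{p\ge0}\frac{(jh)^p}{p!}\,\partial^pb .$$
This is a ring homomorphism with $\sigma_jb-b=O(\varepsilon|b|)$. By completeness it is an isometric automorphism of $K$. By Taylor's formula it sends $g(t)$ to $g(t+jh)$, so it maps $X_0(K)$ bijectively to $X_j(K)$.

The moderate numbers form a valuation ring of an algebraically closed field. Its residue field $K$ therefore lifts to a subfield containing the values of $\Bbbk(S)$ at $t+jh$. Hence every $K$-point of $X_j$, or of $X_j^{\rm sing}$, is represented by a point of that variety. We regard $\sigma_j$ as an external map on points, defined up to negligible error. It also acts on polynomials through their coefficients.

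Near a given point we use an affine chart, say $Z_0\neq0$, in which the point is bounded. There
$$\omega_j=i\partial\bar\partial\phi_j,\qquad \omega_j^n=e^{-\phi_j}|\Omega|^{2/k_0},\qquad \phi_j=\varphi_j+k_0^{-1}\log\textstyle\sum|Z_\alpha/Z_0|^2,$$
where $\Omega=Z_0^{-1}$. By the gradient estimate, $|\nabla\varphi_j|\lesssim1$. With (2.1), it also gives the Hölder comparison with the Fubini–Study distance (cf. [GKSS])
$$d_{FS}\lesssim d_j\lesssim d_{FS}^{1/A}.\tag{3.1}$$
In particular, negligible errors in points are harmless.

For $r=\varepsilon^\lambda$ with $\lambda\ge0$, put $B^-(x,r)=\bigcup_{\eta>0}B(x,\varepsilon^\eta r)$. Define $\mathbb B^-$ in the same way from the unit ball $\mathbb B\subset\mathbb C^n$. An internal function on $B^-(x,r)$ means a moderate one defined on $B(x,r')$ for some $r'\approx r$. A *potential* on $B^-(x,r)\subset X_j$ is a function $\psi_j=\phi_j+\mathrm{Re}\,g$, with $g$ holomorphic and $\psi_j=O(r^2)$. Potentials exist by Lemma 1.2(2).

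Enlarge $A$ once more. For non-negligible $\ell$, Section 2 provides two kinds of polynomials $P$ *of size $\ell$ at $y$*. They have degree at most $A$ and coefficients $O(\ell^{-A})$, vanish at $y$, and satisfy $|P|\lesssim(1+d_y/\ell)^A$.

- **Separating polynomials.** If $d(y,y')=\ell$, (2.1) gives one with $P(y')=1$.
- **Charts.** Suppose $\ell=\varepsilon^\lambda\le\rho(y)$ with $\lambda>0$. Approximating holomorphic coordinates by Proposition C gives an $n$-tuple $P$ with an inverse $f:\mathbb B\to B(y,\ell/2)$. The metric $\ell^{-2}f^*\omega$ is uniformly equivalent to the Euclidean one, with bounded derivatives. We call $f$ a *chart of size $\ell$*.

To $B(x,r)$ we attach a *frame* $F$. It consists of the affine coordinates together with an Auerbach basis of the polynomials of degree at most $A$, for the norm
$$\max\{\sup\nolimits_{B(x,2r)}|P|,\ r^A|\text{coefficients of }P|\}.$$
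For $r=1$ we take the monomials instead; they serve on any bounded part of the affine chart. A polynomial of size at least $\delta r$ at $y\in B(x,r)$, where $\delta\le1$, is a combination of $F$ with coefficients $O(\delta^{-A})$. Consequently, up to negligible errors,
$$|F(y)-F(y')|\gtrsim\min\{1,d(y,y')/r\}^A .\tag{3.2}$$

### 3.3. Transport of functions and charts

Write $\sigma=\sigma_j$. The next two lemmas also hold for $\sigma^{-1}$.

**Lemma 3.2.** *Suppose $\sigma$ maps $B=B^-(x,r)$ onto $B^-(\sigma x,r)$. Then on $B$,*
$$d_j(\sigma y,\sigma y')/r\lesssim(d_0(y,y')/r)^{1/A}.$$
*For each holomorphic $g$ on $B$ there is a holomorphic function $\sigma g$ on $B^-(\sigma x,r)$ with $(\sigma g)(\sigma y)=\sigma(g(y))$.*

*Proof.* Let $P$ separate $\sigma y$ from $\sigma y'$, at distance $\ell$. Since $\sigma$ preserves absolute values, $|\sigma^{-1}P|\lesssim(r/\ell)^A$ on $B$. The gradient estimate gives $1\lesssim(r/\ell)^Ad_0(y,y')/r$, which is the first assertion.

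Let $P_M$ be the polynomials approximating $g$ from Proposition C. By the first assertion for $\sigma^{-1}$, for $M'\ge M$ we have
$$|\sigma P_M-\sigma P_{M'}|\lesssim\varepsilon^{M\eta/A}\sup|g|\quad\text{on }B(\sigma x,\varepsilon^\eta r).$$
A diagonal choice, with $M_i\to\infty$ and $\eta_i\to0$ slowly, defines $\sigma g$. ∎

**Lemma 3.3.** *For each chart $f$ of $X_0$ there is a holomorphic embedding $f_j:\mathbb B^-\to X_j^{\rm reg}$ with $f_j(\sigma z)=\sigma f(z)$. Write $f_j^*\Omega=J_j\,(dz)^{k_0}$. The Taylor coefficients of $f_j$ and $J_j$ are the images under $\sigma$ of those of $f$ and $J_0$.*

*Proof.* Apply $\sigma$ to the Taylor series of $f$ and truncate at a slowly increasing degree. This gives a map $\tilde f$ into affine space with $\tilde f(\sigma z)=\sigma f(z)$ over $K$.

By (3.1), $f(z)$ is a smooth $K$-point of $X_0$, and $P=f^{-1}$ is étale there. So $\tilde f(z)$ is a smooth $K$-point of $X_j$ at which $\sigma P$ is étale with value $z$. The relevant Jacobian minors are therefore non-negligible.

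By the quantitative inverse function theorem, for some $M$ there is exactly one point $f_j(z)\in X_j$ within $\varepsilon^M$ of $\tilde f(z)$ at which $\sigma P=z$. It is regular and negligibly close to $\tilde f(z)$. On $|z|\le\varepsilon^\eta$ one exponent $M$ suffices, since otherwise a diagonal sequence would admit none. Uniqueness makes $f_j$ holomorphic, and we let $\eta_i\to0$ slowly.

Finally, $\Omega/(dP)^{k_0}$ is a rational function, regular at these points, whose formation commutes with $\sigma$. ∎

### 3.4. A linear improvement lemma

Let $B$ be either $X_0$, or a ball $B^-(x,r)$ with the metric rescaled so that $r=1$. Let $\kappa$ and $\delta$ be positive powers of $\varepsilon$. Let $w=O(\kappa)$ be an external real function on $B$ satisfying:

- **(L1)** There is an internal $\hat w$ with $w-\hat w=O(\kappa\delta^{10})$ on $\{\rho\ge\delta\}$.
- **(L2)** If $\rho(y)\ge\delta$, there is a smooth internal $u_y$ on $B(y,\delta^2)$ with $w-u_y=O(\kappa\delta^{10})$ and $\Delta u_y=O(\kappa)$.
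- **(L3)** For each $y$ there are $y_\pm$ with $d(y,y_\pm)\lesssim\delta^{1/4}$ and $\rho(y_\pm)\gtrsim\delta^{1/2}$, such that
$$w(y_-)-O(\kappa\delta^{1/4})\le w(y)\le w(y_+)+O(\kappa\delta^{1/4}).$$

**Lemma 3.4.**

1. *Let $B$ be a ball. Suppose $w$ and all $\Delta u_y$ are $O(b)$, where $b\ge\kappa\delta^{1/8}$. For each positive power $r'\ge\delta^{1/20}$ of $\varepsilon$, there is a holomorphic $g=O(b)$ on $B^-(x,r')$ with $w-\mathrm{Re}\,g=O(br'^2)$.*
2. *Let $B=X_0$. If all $\Delta u_y+u_y$ and $w(x_\nu(t))$ are $O(\kappa\delta)$, then $w=O(\kappa\delta^{1/(8n)})$.*

*Proof.* In case (1) we work on $B(x,3\varepsilon^\eta)$ with $\eta$ arbitrarily small. In case (2) we work on $X_0$ and put $\eta=0$.

By (L1), the conditions on $u_y$ can be expressed through $\hat w$ when $\rho(y)\geq 2\delta$. So these $u_y$ may be chosen internally. Patch them into a function $w_1$ by a partition of unity at scale $\delta^2$. By interior estimates for $u_y-u_{y'}$, the derivatives of the partition contribute $O(\kappa\delta)$ to $\Delta w_1$ in case (2), and $O(b)$ in case (1).

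Let $\zeta$ be a cutoff at scale $\delta$, vanishing on $\{\rho\le3\delta\}$ and equal to $1$ on $\{\rho\ge4\delta\}$. Then
$$\Delta(\zeta w_1)=\zeta\Delta w_1+g',\qquad |g'|\lesssim\kappa\delta^{-2}\mathbf 1_{\{\rho\le4\delta\}}.$$
Extend $g'$ by zero and put $v=\zeta w_1+Gg'$. By (1.1) and (1.2),
$$\Delta v=\zeta\Delta w_1+O(\kappa\delta^{1/2}),\qquad |Gg'|\lesssim\kappa\min\{1,(\delta/\rho)^{1/2}\}.$$
Thus $|\nabla v|\lesssim\kappa\varepsilon^{-\eta}$ in the interior, and $v-w=O(\kappa\delta^{1/4})$ where $\rho\gtrsim\delta^{1/2}$. By (L3),
$$v-w=O(\kappa\delta^{1/4}\varepsilon^{-\eta})\tag{3.3}$$
on all of $B(x,\varepsilon^\eta)$, respectively $X_0$.

In case (1), the error in (3.3) is at most $br'^2$ for small $\eta$. By Lemma 2.1, $w$ is within $O(br'^2\varepsilon^{-2\eta})$ of the real part of a holomorphic function on $B(x,r')$. This holds for every small $\eta$. Hence it holds with $\eta=0$ for a nearly best approximation to one fixed internal $v$. Normalize $\mathrm{Im}\,g(x)=0$ and use the gradient estimate to bound $g$.

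In case (2), $\|(\Delta+1)v\|_{L^2}\lesssim\kappa\delta^{1/2}$. By Proposition 1.5(3), $v$ is that close in $L^2$ to some $v_0\in\mathcal N_t$. Both have gradient $O(\kappa)$, so $v-v_0=O(\kappa\delta^{1/(2n+2)})$. Evaluating at the $x_\nu(t)$ bounds $v_0$ by the same quantity. ∎

## 4. The first-order estimate

Put $\sigma=\sigma_1$, $\alpha=1/(2A^2)$ and $a=1/(100A^3)$. In this section $\kappa=\varepsilon^a$ and $W=\varphi_1\circ\sigma-\varphi_0$. Consider the statement:

**Q($r$).** *For every $x$, the map $\sigma$ sends $B^-(x,r)$ onto $B^-(\sigma x,r)$, and these balls carry potentials with $\psi_1\circ\sigma-\psi_0=O(\kappa r^2)$.*

**Proposition 4.1.** *Suppose $W=O(\kappa)$. Then:*

1. *Q($\varepsilon^\lambda$) holds for all $\lambda\ge0$;*
2. *for every chart of size $\ell$, we have $\ell^{-2}(f_1^*\omega_1-f^*\omega_0)=O(\kappa)$ with all derivatives;*
3. *$W=O(\varepsilon^{a+\gamma})$ for some $\gamma>0$.*

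*Proof.* By (3.1), Q(1) holds with $\psi_j=\phi_j$. Assume Q($r$). Divide the metrics and potentials by $r^2$, and set $w=\psi_1\circ\sigma-\psi_0$ on the resulting ball $B$. Steps 1–4 are symmetric in $X_0$ and $X_1$.

**Step 1: an internal approximation.** The potentials have gradient $O(1)$. So Lemma 3.2 gives
$$w(y)-w(y')=O\big(d_0(y,y')^{1/A}\big).\tag{4.1}$$
For each $y$, choose internally a point $Ty\in X_1$ with $|(\sigma F)(Ty)-F(y)|\le\varepsilon^{1/2}$. This is possible because $\sigma y$ is such a point. By (3.2), $d_0(\sigma^{-1}Ty,y)\lesssim\varepsilon^{1/(2A)}$. Hence
$$d_1(Ty,\sigma y)\lesssim\varepsilon^\alpha,\qquad \hat w:=\psi_1\circ T-\psi_0=w+O(\varepsilon^\alpha).$$

**Step 2: the equation in a chart.** Let $f$ be a chart at $y\in B$ of rescaled size $\ell\le1$. Put
$$u=\psi_1\circ f_1\circ f^{-1}-\psi_0,\qquad \tilde u=\phi_1\circ f_1\circ f^{-1}-\phi_0 .$$
Since $f_1(z)=\sigma f(\sigma^{-1}z)$, Lemma 3.2 gives $u=w+O(\varepsilon^\alpha)$ and $\tilde u=W+O(\varepsilon^\alpha)$. The two Monge–Ampère equations and Lemma 3.3 give
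$$\log\frac{(\omega_0+i\partial\bar\partial u)^n}{\omega_0^n}=-\tilde u+\frac2{k_0}\log\Big|\frac{J_1}{J_0}\Big|=-\tilde u+O(\varepsilon).\tag{4.2}$$
By the arithmetic–geometric mean inequality, $\Delta u\ge-O(\kappa)$, whatever $\ell$ is.

The right side of (4.2) is $-r^2u$ plus a pluriharmonic function of size $O(\kappa)$. If $\ell\ge\kappa^{1/4}$, Savin's small perturbation theorem [Sav] and Schauder estimates give
$$\nabla^ku=O(\kappa\ell^{-k})\quad\text{for all }k.\tag{4.3}$$
In that case $f_1\circ f^{-1}$ is almost isometric, $\rho(\sigma y)\gtrsim\ell$, and
$$\Delta u=-\tilde u+O(\kappa^2\ell^{-4}).\tag{4.4}$$

**Step 3: distances.** Put $\ell_0=\kappa^{1/(20n)}$ and $\delta=\ell_0^{1/A}$. We claim that
$$d_1(\sigma y,\sigma y')+\delta\approx d_0(y,y')+\delta\quad\text{on }B.\tag{4.5}$$
By symmetry it suffices to bound the left side. By Lemma 3.2 we may assume $d_0(y,y')\ge4\ell_0$.

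By (1.1), $\rho^{-2}$ has bounded integral on unit balls. The segment inequality gives a minimizing geodesic from $B(y,\ell_0)$ to $B(y',\ell_0)$ along which $\int\rho^{-2}\le C\ell_0^{-4n}$. Since $\rho$ is $1$-Lipschitz, $\rho\ge c\ell_0^{4n}\ge\kappa^{1/4}$ on this geodesic.

Subdivide it into segments of length comparable to $\kappa^{1/2}$. By Steps 1 and 2, $T$ expands the distance between consecutive division points by a factor at most $3$. Since $T$ is internal, we may sum these inequalities. Lemma 3.2 handles the two ends, proving (4.5).

**Step 4: non-concentration.** We verify (L3) at $y_0\in B$. Put $\delta_1=\delta^{1/2}$ and $\delta_2=\varepsilon^{\alpha/8}$. On $B'=B(y_0,2\delta^{1/4})$, let
$$\Gamma=\delta_1^{-1}d_{y_0}^2+C\delta_1H_{2\delta_1}+CH_{2\delta_2}.$$
For large $C$, (1.2) and Laplacian comparison give $\Delta\Gamma\le-\delta_1^{-1}$ on $\{\rho<2\delta_1\}$. Also $\Gamma\ge1$ where $d_{y_0}\ge\delta^{1/4}$ or $\rho\le\delta_2$.

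Choose $\kappa'\approx\kappa$ with $\kappa'\ge2\sup_{B'}|\hat w|$. Let $M$ be the supremum of $\hat w$ on $B'\cap\{\rho\ge\delta_1\}$. We claim that $\hat w-M-\kappa'\Gamma\le0$ on $B'$.

Otherwise, choose $y$ where this function is positive and within $\varepsilon$ of its supremum. Then $d_{y_0}(y)<\delta^{1/4}$ and $\delta_2<\rho(y)<\delta_1$. On $B(y,\delta_2^2)$, Step 2 gives $u=\hat w+O(\varepsilon^\alpha)$ with $\Delta(u-\kappa'\Gamma)\ge\kappa$. Somewhere on that ball, $u-\kappa'\Gamma$ exceeds its central value by $c\kappa\delta_2^4=c\varepsilon^{a+\alpha/2}$. This contradicts the choice of $y$.

Now take $y_1$ within $C\delta_2^{1/2}$ of $y_0$ with $\rho(y_1)\ge\delta_2^{1/2}$. Then $\Gamma(y_1)\lesssim\delta_1$, and (4.1) gives $w(y_0)\le M+O(\kappa\delta_1)$. This provides $y_+$. The same argument on $X_1$, with Steps 2 and 3, provides $y_-$.

**Step 5: conclusion.** We have verified (L1)–(L3). Let $r'\ge\delta^{1/20}$ be a positive power of $\varepsilon$. By (4.5), $\sigma$ maps $B^-(x,r')$ onto $B^-(\sigma x,r')$. Lemma 3.4(1), with $b=\kappa$, gives $w=\mathrm{Re}\,g+O(\kappa r'^2)$ there.

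Choose a potential $\psi_0'=\psi_0-\mathrm{Re}\,g_0$ on this ball, with $g_0=O(1)$. Put $\psi_1'=\psi_1-\mathrm{Re}\,\sigma(g_0+g)$. Then
$$\psi_1'\circ\sigma-\psi_0'=w-\mathrm{Re}\,g+O(\varepsilon)=O(\kappa r'^2).$$
So Q($rr'$) holds. As $\delta$ is independent of $r$, finitely many steps reach any $\varepsilon^\lambda$. This proves (1).

Assertion (2) is (4.3), with $r$ equal to the size of the chart. For (3), take $r=1$, so that $u=\tilde u$. The map $T$ is then defined on all of $X_0$, using finitely many affine charts. Proposition 1.5(2) and (3.1) give $W(x_\nu(t))=O(\varepsilon^\alpha)$. By (4.4), Lemma 3.4(2) applies to $W$. ∎

**Corollary 4.2.** *If the $U_i$ are small enough, the hypothesis of Proposition 4.1 holds with $\varepsilon=|h|$, for each pair $(X_0,X_j)$.*

*Proof.* We treat $j=1$; the other cases are identical. Let $v$ be the supremum of $|\varphi_1(y')-\varphi_0(y)|$ over pairs with $d_{FS}(y,y')\le|h|^{1/2}$. The construction of $\sigma$ with $\varepsilon=|h|$ shows that every $y$ belongs to such a pair.

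Now take $\varepsilon=\max\{|h|,v^{1/a}\}$. By Proposition 1.5(1), this is as small as §3.2 requires once the $U_i$ are small. By (3.1), the above pairs satisfy
$$\varphi_1(y')-\varphi_0(y)=W(y)+O(\varepsilon^{1/(2A)}).$$
Thus $W=O(\varepsilon^a)$. Proposition 4.1(3) then gives $v<\varepsilon^a$, which forces $\varepsilon=|h|$. ∎

## 5. Higher-order estimates

From now on $\varepsilon=|h|$. For a family $(g_j)$ put $\mathsf D^pg=\sum_{j=0}^p(-1)^{p-j}\binom pjg_j$. For functions on $X_j$, the symbol $\mathsf D^p\psi$ refers to the family $\psi_j\circ\sigma_j$. Set $q_0=0$ and $q_p=a(p+1)/2$ for $p\ge1$. Then
$$q_p+q_{p'}=q_{p+p'}+\tfrac a2\quad(p,p'\ge1),\qquad q_p+p'\ge q_{p+p'}+\tfrac12\quad(p\ge0,\ p'\ge1).\tag{5.1}$$

We estimate differences of composite functions by Newton interpolation. The polynomial $g^*(s)=\sum_{p<m}\binom sp\mathsf D^pg$ satisfies $g_j=g^*(j)$ for $j<m$, and $g_m=g^*(m)+\mathsf D^mg$. An $m$-th difference of a smooth function is bounded by its $m$-th derivative, to which the chain rule applies.

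Consider the statement:

**P($m,q$).** *For every $x$ and $r=\varepsilon^\lambda$, there are potentials $\psi_j$ on $B^-(\sigma_jx,r)$, $0\le j\le m$, with*
$$\mathsf D^p\psi=O(\varepsilon^{q_p}r^2)\ \ (p<m),\qquad \mathsf D^m\psi=O(\varepsilon^qr^2).$$
*For $r=1$ one can take $\psi_j=\phi_j$.*

**Proposition 5.1.** *P($m,q_m$) holds for every $m\ge1$.*

In the next two lemmas, assume P($m,q$) with $m\ge2$ and $a\le q\le q_m$. Take any potentials satisfying its estimates on a ball $B$, and rescale so that $r=1$. Put $w=\mathsf D^m\psi$ and $W=\mathsf D^m\varphi$. Note that $\mathsf D^m\phi=W+O(\varepsilon^m)$.

**Lemma 5.2.** *Let $f$ be a chart of size $\delta\le1$ at $y\in B$, and put $u_j=\psi_j\circ f_j$.*

1. *With all derivatives, $\mathsf D^pu=O(\varepsilon^{q_p})$ for $p<m$, and $\mathsf D^mu=O(\varepsilon^q)$.*

*There is $C_m$ such that, if $e:=\varepsilon^{q+a/2}\delta^{-C_m}\le\varepsilon^q$, the following also hold.*

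2. *The function $u_y=(\mathsf D^mu)\circ f^{-1}$ satisfies $u_y=w+O(e)$ and $\Delta u_y=-W+O(e)$.*
3. *Suppose that $y_0=y$ and $y_j\in X_j$ satisfy*
$$|\mathsf D^p((\sigma_jF)(y_j))|\le\varepsilon^p/\delta\qquad(1\le p\le m).\tag{5.2}$$
*Then $\mathsf D^m(\psi_j(y_j))=w(y)+O(e)$.*

*Proof.* By Proposition 4.1(2), all derivatives of the $u_j$ are $O(1)$. By interpolation, a bound $O(\varepsilon^{q'})$ for $\mathsf D^pu$ therefore passes to all its derivatives.

Suppose (1) is known below order $p$. Let $z_j\in\mathbb B^-$ satisfy $\mathsf D^kz=O(\varepsilon^k\delta^{-C})$ for $1\le k\le p$. Interpolate $u_j$ in degree $p-1$ and $z_j$ in degree $p$. Every term in the $p$-th derivative of the composite contains a derivative of $z$. So (5.1) gives
$$\mathsf D^p(u_j(z_j))=(\mathsf D^pu)(z_p)+O(\varepsilon^{q_p+1/2}\delta^{-pC}).\tag{5.3}$$
Take $z_j=\sigma_jz$, for which $C=0$. The left side is then $\mathsf D^p\psi(f(z))$. Since $\sigma_p$ permutes $\mathbb B^-$, induction proves (1), and also $u_y=w+O(e)$. The same argument applies to $\phi_j\circ f_j$.

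Next apply $\mathsf D^m$ to the equation
$$\log\det(\delta^{-2}\partial\bar\partial u_j)=-\phi_j\circ f_j+\tfrac2{k_0}\log|J_j|+\text{const}.$$
By Lemma 3.3, $\mathsf D^m\log|J|=O(\varepsilon^m)$. On the left, the linear term is $\Delta u_y$. Every other term contains at least two differences, and is $O(e)$ by (5.1). This proves (2).

For (3), (3.2) gives $d_0(\sigma_j^{-1}y_j,y)\lesssim(\varepsilon/\delta)^{1/A}$. Hence $y_j=f_j(z_j)$ with $z_j=(\sigma_jP)(y_j)\in\mathbb B^-$, where $P=f^{-1}$. Expand $P$ in the frame, with coefficients $O(\delta^{-A})$. The product rule and (5.2) give $\mathsf D^pz=O(\varepsilon^p\delta^{-A-1})$. Conclude by (5.3), (1) and (2). ∎

**Lemma 5.3.** *Let $B'=B^-(y,r')\subset B$ carry potentials $\psi_j'$ as in P($m,q$), and put $w'=\mathsf D^m\psi'$. There is a holomorphic $Q=O(\varepsilon^q)$ on $B'$ with $w=w'+\mathrm{Re}\,Q+O(\varepsilon^{q+1/2})$.*

*Proof.* Write $\psi_j-\psi_j'=\mathrm{Re}\,g_j$, with $g_j(\sigma_jy)$ real. The functions $Q_p=\mathsf D^p(\sigma_j^{-1}g_j)$ are holomorphic and $O(1)$ on $B'$. For $z\in B'$,
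$$g_j(\sigma_jz)=\sum_{k\le j}\binom jk\sigma_j(Q_k(z)).$$
The series defining $\sigma_j$ therefore gives
$$\mathsf D^pg=Q_p+O(\varepsilon|Q_p|)+\sum_{k<p}O(\varepsilon^{p-k}|Q_k|).$$
The real part of the left side, and its value at $y$, obey the bounds in P($m,q$).

Inductively, the last sum is $O(\varepsilon^{q_p+1/2})$. The gradient estimate bounds $Q_p$ by its real part and its value at $y$, and the term $O(\varepsilon|Q_p|)$ is absorbed by finitely many iterations. We obtain $Q_p=O(\varepsilon^{q_p})$ for $p<m$, and $Q_m=O(\varepsilon^q)$. Take $Q=Q_m$. ∎

*Proof of Proposition 5.1.* The case $m=1$ is Section 4. Assume P($m-1,q_{m-1}$). Section 4, applied to $(X_0,X_m)$, gives a pair of potentials $\psi_0',\psi_m'$. Write $\psi_0=\psi_0'+\mathrm{Re}\,g$ with $g=O(r^2)$, and put $\psi_m=\psi_m'+\mathrm{Re}\,\sigma_mg$. This proves P($m,a$).

It remains to improve any $q\in[a,q_m]$ by a fixed amount. Put $\kappa=\varepsilon^q$, and define $\delta$ by $\delta^{C_m+10}=\varepsilon^{a/2}$. We check the hypotheses of Lemma 3.4.

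- Lemma 5.2(2) gives (L2).
- Condition (5.2) is internal, and the points $\sigma_jy$ satisfy it. Choosing a solution internally for each $y$ gives (L1), by Lemma 5.2(3).
- Apply Lemma 5.3 with $r'=\delta^{1/6}$. It shows that $w$ oscillates by $O(\kappa\delta^{1/3})$ on balls of radius $C\delta^{1/2}$. This gives (L3).

The same verifications apply to $W$ on $X_0$. The points $x_\nu(t+jh)$ satisfy (5.2), so Proposition 1.5(2) gives $W(x_\nu(t))=O(\kappa\delta)$. By Lemma 3.4(2),
$$W=O(b),\qquad b=\kappa\delta^{1/(8n)}.$$

We now propagate this gain down the scales. Suppose $w=O(b)$ on a rescaled ball, as is the case for $r=1$. By Lemma 5.2(2), $\Delta u_y=O(b)$. For $r'\ge\delta^{1/20}$, Lemmas 3.4(1) and 5.3 give
$$w'=\mathrm{Re}(g-Q)+O(br'^2)\quad\text{on }B^-(x,r').$$
Replace $\psi_m'$ by $\psi_m'-\mathrm{Re}\,\sigma_m(g-Q)$. The lower differences do not change, and $w'$ becomes $O(br'^2)$. Finitely many such steps reach any scale. Thus $q$ improves by an amount independent of $q$. ∎

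## 6. Geometric applications

### 6.1. Integrals over the fibres

Fix $m\ge2$. Call a family of internal functions $g_j$ on $X_j^{\rm reg}$ *$r$-tame* if $\sup|g_j|\lesssim1$ and, for every chart of size at most $r$,
$$\mathsf D^p(g_j\circ f_j)=O(\varepsilon^{q_p})\qquad(1\le p\le m).$$
In a chart of size $\ell$, Proposition 5.1 and Lemma 5.2(1) give these bounds for $\ell^{-2}f_j^*\omega_j$ and for $\varphi_j\circ f_j$. Lemma 3.3 gives them for $f_j$ and $\ell^{-1}df_j$. So if $\chi$ is an ambient form with derivatives $O(1)$, the densities of $\chi\wedge\omega_j^k$ and $\varphi_j\chi\wedge\omega_j^k$ with respect to $\omega_j^n$ are $1$-tame.

**Proposition 6.1.** *For a $1$-tame family, $\mathsf D^m\int_{X_j}g_j\omega_j^n=O(\varepsilon^{q_m})$.*

*Proof.* Let I($q$) be the assertion that this difference is $O(\varepsilon^qr^{2n})$ for every $r=\varepsilon^\lambda$ and every $r$-tame family supported in $\sigma_jB(x,r)$. For $r=1$ there is no support condition. Then I(0) follows from Proposition 4.1(1).

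Assume I($q$). When $r=1$, first use an ambient partition of unity to work in one affine chart. Let $\delta$ be a fixed, sufficiently small positive power of $\varepsilon$, and put $\ell=\delta r$.

For $y\in B(x,r)$, consider the polynomials separating $y$ from points at distance at least $\ell$. Take an Auerbach basis for their balanced convex hull and multiply it by a constant. This gives, internally in $y$, a tuple $P^y=\sum c^y_\beta F_\beta$ with $c^y_\beta=O(\delta^{-A})$, such that
$$|P^y|\le\tfrac12\ \text{ on }B(y,\ell')\ \text{ for some }\ell'\approx\ell,\qquad |P^y|\ge3\ \text{ outside }B(y,\ell).$$
Put $P^y_j=\sum c^y_\beta\,\sigma_jF_\beta$. In the charts of size at most $r$ that meet the support, its differences are $O(\varepsilon^p\delta^{-A})$.

Compose the $P_j^y$ with a fixed cutoff, let $y$ run over an $\ell'/2$-net, and divide by the sum. This internal partition of unity splits $g_j$ into $\ell$-tame families supported in the sets $\sigma_jB(y,\ell)$.

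If $\rho(y)\ge\delta^{1/2}r$, the corresponding piece lies in one chart of size $\delta^{1/2}r$. Integration in that chart gives a contribution $O(\varepsilon^{q_m}\ell^{2n})$. Every other piece contributes $O(\varepsilon^q\ell^{2n})$ by I($q$). These bounds are uniform in $y$, because the pieces are internal. Summing with (1.1) gives
$$\mathsf D^m\int g_j\omega_j^n=O\big((\varepsilon^{q_m}+\varepsilon^q\delta^{5/4})\,r^{2n}\big).$$
Finitely many iterations give I($q_m$). ∎

### 6.2. Proof of Theorem A

Shrink $S$ as in §3.2 and fix $m\ge2$. Near $t^*\in S$, take the potentials of Proposition 1.5. Consider the functions
$$\varphi_t(z)\ \text{ in product charts of the smooth locus},\qquad\int_{X_t}\chi\wedge\omega_t^k,\qquad \int_{X_t}\varphi_t\,\chi\wedge\omega_t^k .$$
Call $t^*$ *good* if it has a neighbourhood over which each of these functions has $m$-th differences locally uniformly bounded by a constant times $|h|^{q_m-1}$, in every real coordinate direction of $S$.

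We claim that the points which are not good are not Zariski dense. Otherwise they contain a generic sequence $(t_i^*)$. Choose $U_i$ as in Corollary 4.2. Over $U_i$ the estimate fails for some function, on some compact set. The function is bounded, so there are arbitrarily small steps $h_i$ for which its $m$-th difference exceeds $|h_i|^{q_m-1}$.

Choose $h_i$ so small that the constants attached to the chart or to $\chi$ are $O(1)$ for $\varepsilon=|h|$. For almost all $i$, the coordinate direction and the type of function are the same. For the integrals, Proposition 6.1 bounds the difference by $O(\varepsilon^{q_m})$. For $\varphi$, the points $(z,t+jh)$ satisfy (5.2) and have $\rho\approx1$, so Proposition 5.1 and Lemma 5.2(3) give the same bound. This contradiction proves the claim.

A bounded function whose $m$-th differences in each coordinate direction are locally at most $C|h|^q$, with $q<m$, is of class $C^{k}$ for every integer $k<q$ [Nik]. In the fibre directions we have uniform bounds of all orders, by §1.3. Since $q_m\to\infty$, this proves (1), (2) and the assertion on $\mathbf E_t(\varphi_t)$.

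Up to normalization, the Weil–Petersson form is
$$-\pi_*\theta^{n+1}-(n+1)V\,i\partial\bar\partial\,\mathbf E_t(\varphi_t),$$
where $V$ is the volume of the fibres. The first term is smooth on the Zariski open set over which a resolution of $\mathcal X$ is a submersion. This proves (3). ∎

### 6.3. Proof of Theorem B

The K-stable locus is Zariski open in the parameter space of embedded $\mathbb Q$-Fano varieties, and its members are Kähler–Einstein [Xu]. After shrinking $\mathbb D$, the family is pulled back by a holomorphic map $c$ into this locus. If $c$ is constant there is nothing to prove.

Otherwise, let $S$ be the Zariski closure of the image of $c$ in the K-stable locus. It is irreducible, so Theorem A applies. The points where $c(t)\notin S_m$ or $dc=0$ form a discrete subset of $\mathbb D$. Away from them, test forms extend locally over the base to the family over $S$. By uniqueness, the Kähler–Einstein metrics are those of Theorem A, and the result follows. ∎
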